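\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{rema}{Remark}[section]

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\title{\textbf{A characterization of Gaussian processes of finite $\psi$-variation, and two-sided bounds for their truncated variations and level crossings}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to universal constants, the expected $\psi$-variation of an arbitrary centered Gaussian process indexed by a subset of the line. In particular we obtain a necessary and sufficient condition on the covariance for finite $p$-variation, which closes the gap between the two conditions given by Jain and Monrad in 1983. The paths have finite $p$-variation if and only if, after a deterministic change of time, the process is $1/p$-H\"older at every fixed time, with bounded expected H\"older constants. No stationarity, self-similarity or regularity of the covariance is assumed. As applications we give two-sided bounds for all moments of the truncated variation and of the numbers of level crossings of Gaussian processes, an explicit series test, a general form of Taylor's formula for the limiting variation, and a criterion for tightness in the $p$-variation norm.
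\end{abstract}

\section{Introduction}

Let $T\subset\R$ and let $\psi:[0,\infty)\to[0,\infty)$ be continuous, non-decreasing and unbounded, with $\psi(0)=0$. The \emph{$\psi$-variation} of a function $f:T\to\R$ is
\[
V_\psi(f)=V_\psi(f,T):=\sup_{n\ge1}\ \sup_{t_0<\dots<t_n,\ t_i\in T}\ \sum_{i=1}^n\psi\big(|f(t_i)-f(t_{i-1})|\big).
\]
The choice $\psi(x)=x^p$ gives the \emph{$p$-variation} $V_p(f)$, on which Young integration and rough path theory are based. The choice $\psi(x)=(x-c)_+$, $c>0$, gives the \emph{truncated variation} $\TV^c(f)$, which measures how many times $f$ crosses strips of width $c$.

Let $X=(X_t)_{t\in T}$ be a centered Gaussian process and let $d(s,t)=\|X_t-X_s\|_2$. Bednorz and {\L}ochowski \cite{BL25} proved tail bounds for $\TV^c(X)$, optimal for large deviations, when $X$ is a fractional Brownian motion (fBm). They deduced bounds for the numbers of its level crossings, see also \cite{DLMP}. Their estimates use self-similarity and stationarity of increments. Their earlier paper \cite{BL15} gives upper bounds under a H\"older condition on the increments. For the \emph{supremum} of a Gaussian process no such structure is needed: by the theorem of Fernique and Talagrand \cite{Tal87}, $\E\sup_tX_t$ is always comparable with the functional $\gamma_2(T,d)$. It is natural to ask for a theorem of the same generality for variations.

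Even the question when $V_p(X)$ is finite has had only partial answers. L\'evy showed that Brownian motion has finite $p$-variation exactly for $p>2$, and Taylor \cite{Taylor} found the optimal function $\psi(x)=x^2/\log\log(1/x)$. Taylor's theorem was extended to fBm and to other processes with stationary increments and regular $d$ in \cite{KK,MR,DN}. For general Gaussian processes and $p>1$, Jain and Monrad \cite{JM} proved that
\begin{equation}\label{JM}
V_{\Psi}(d)<\infty\quad\Longrightarrow\quad V_p(X)<\infty\ \text{a.s.}\quad\Longrightarrow\quad V_p(d)<\infty .
\end{equation}
Here $\Psi(x)=x^p(\log\log(1/x))^{p/2}$ for small $x$, and the variations of $d$ are defined with $d(t_{i-1},t_i)$ in place of $|f(t_i)-f(t_{i-1})|$. Their criterion is a basic tool for Gaussian rough paths \cite{FGGR}, and the sufficient condition has been extended to other functions $\psi$ and other increment conditions in \cite{BW,FV,HY}. Neither implication in \eqref{JM} can be reversed. Formally, Talagrand's theorem applies to $V_p(X)^{1/p}$, but the index set then consists of all partitions together with all vectors of coefficients, which only restates the problem. Apart from this restatement, to our knowledge no necessary and sufficient condition has been known for any $p>1$.

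In this paper we find such a condition. Recall that a function has finite $p$-variation if and only if it is $1/p$-H\"older after a change of time. For a random path this change of time is random. We prove that it can be taken deterministic, provided that the H\"older condition is required at one point at a time. Namely, $V_p(X)<\infty$ a.s.\ \emph{if and only if} there is a deterministic, bounded, non-decreasing function $F$ such that
\begin{equation}\label{intro1}
\sup_{t\in T}\ \E\sup_{s\in T}\frac{|X_s-X_t|}{|F(s)-F(t)|^{1/p}}<\infty,
\end{equation}
or, in terms of the covariance alone,
\[
\sup_{t\in T}\ \gamma_2\left(\left\{\frac{X_s-X_t}{|F(s)-F(t)|^{1/p}}:\ s\in T\right\}\right)<\infty .
\]
Partitions have disappeared, and only processes indexed by $T$ remain. This is Theorem \ref{th:iff}. Theorems \ref{th:clock} and \ref{th:cov} are two-sided estimates of $\E V_\psi(X)$ which hold for every $\psi$, with constants independent of $\psi$, $T$ and $X$. Theorem \ref{th:nongauss} covers Rademacher series, Wiener chaoses and Gaussian rough paths.

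The main point is the construction of $F$. The weak type $(1,1)$ inequality for the maximal function shows that for \emph{every} measure on the time axis \emph{some} point of its support is good. The Knaster--Kuratowski--Mazurkiewicz lemma then yields \emph{one} measure for which \emph{all} points are good. Finally, a dilation inequality for Gaussian measures turns the resulting weak estimate into a strong one. Several ingredients have precedents. Covering arguments connect variation with pointwise behaviour in \cite{Taylor}. The particular change of time given by the variation of $d$ is used in \cite{JM,BW}. Fixed point arguments serve to compare the two forms of the majorizing measure functional in \cite{MN,BDOS}, and improving a weak estimate by a change of measure is the theme of Nikishin--Maurey factorization.

In Sect.~\ref{sec:tv} we treat the truncated variation. There $F$ can be eliminated, and we obtain explicit two-sided bounds for all moments of $\TV^c(X)$ and of the numbers of level crossings. In Sect.~\ref{sec:test} we reduce \eqref{intro1} to a series test when adjacent increments are uniformly non-collinear. In Sect.~\ref{sec:lim} we identify the limiting $\psi$-variation and, for continuous processes, answer the other question studied in \cite{JM}: when is the law of $X$ tight in the $p$-variation norm? The Appendix lists the Gaussian inequalities (G1)--(G4) that we use and contains two auxiliary lemmas, Lemma A and Lemma B.

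\medskip\noindent
{\bf Notation.} The letter $L$ stands for a universal constant $\ge1$, which may change from line to line. We write $a\sim b$ if $a/L\le b\le La$, and subscripts indicate dependence of constants on parameters. By $g$ we denote a standard normal variable and by $\|\cdot\|_q$ the norm of $L^q(\P)$. We put $0/0=0$ and $x/0=\infty$ for $x>0$. We set $\psi^{-1}(y):=\max\{x:\psi(x)\le y\}$, so that $\psi(x)\le y$ if and only if $x\le\psi^{-1}(y)$. We say that $\psi$ satisfies $\Delta_2$ if $\psi(2x)\le D\psi(x)$ for some $D$ and all $x$.

Suprema of families of random variables are essential suprema, hence increasing limits of finite maxima. For a separable process, $V_\psi(X)$ so defined is a.s.\ the $\psi$-variation of the path. For a finite pseudo-metric space $A$,
\[
\gamma_2(A):=\inf\ \max_{x\in A}\sum_{n\ge0}2^{n/2}\diam A_n(x).
\]
The infimum is over refining sequences of partitions $\mathcal A_n$ of $A$ with $\mathcal A_0=\{A\}$ and $\#\mathcal A_n\le2^{2^n}$, and $A_n(x)$ is the cell containing $x$. For infinite $A$ we take the supremum over finite subsets. Sets of random variables carry the $L^2$ distance.

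\section{The $\psi$-variation of Gaussian processes}\label{sec:main}

\subsection{Main results}

A \emph{clock} is a deterministic, bounded, non-decreasing function $F:T\to\R$. We write $F[s,t]:=|F(t)-F(s)|$ and $|F|:=\sup F-\inf F$. For $t\in T$ put
\[
A_F(X,t):=\left\{\frac{X_s-X_t}{\psi^{-1}(F[s,t])}:\ s\in T\right\},\qquad
N_F(X,t):=\sup_{s\in T}\frac{|X_s-X_t|}{\psi^{-1}(F[s,t])}.
\]
If some denominator vanishes while $d(s,t)>0$, we put $\gamma_2(A_F(X,t))=\infty$.

\begin{theo}\label{th:iff}
Let $X$ be a centered Gaussian process on $T\subset\R$ and let $\psi$ satisfy $\Delta_2$. The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\P(V_\psi(X)<\infty)>0$;
\item[(b)] $\E V_\psi(X)<\infty$;
\item[(c)] there is a clock $F$ with $\sup_{t\in T}\E N_F(X,t)<\infty$;
\item[(d)] there is a clock $F$ with $\sup_{t\in T}\gamma_2(A_F(X,t))<\infty$.
\end{enumerate}
\end{theo}

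The next two theorems are quantitative and do not require $\Delta_2$. Define the maximal function
\[
M_F(X,t):=\sup\left\{\frac{\psi(|X_b-X_a|)}{F[a,b]}:\ a,b\in T,\ a\le t\le b,\ a<b\right\}.
\]

\begin{theo}\label{th:clock}
For every $\lambda>1$ there is a constant $C_\lambda$, depending on $\lambda$ only, such that for every $\psi$ and every centered Gaussian process $X$ on $T\subset\R$,
\[
\E V_\psi(X)\ \le\ \inf\Big\{|F|:\ \sup_{t\in T}\E M_F(X,t)\le1\Big\}\ \le\ C_\lambda\,\E V_\psi(\lambda X).
\]
\end{theo}

Let $\Gamma_\psi(X)$ be the infimum of $|F|$ over all clocks such that, for all $s,t\in T$,
\begin{equation}\label{adm}
\E\psi\big(d(s,t)|g|\big)\le F[s,t]\qquad\text{and}\qquad\gamma_2(A_F(X,t))\le1 .
\end{equation}
This quantity is defined directly in terms of the covariance.

\begin{theo}\label{th:cov}
For every $\psi$ and every centered Gaussian process $X$ on $T\subset\R$,
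\[
L^{-1}\,\Gamma_\psi(X/L)\ \le\ \E V_\psi(X)\ \le\ L\,\Gamma_\psi(LX).
\]
\end{theo}

\begin{rema}\rm
For $\psi(x)=x^p$, a clock satisfying the first condition in \eqref{adm} exists exactly when $V_p(d)<\infty$. Thus the second condition is what has to be added to the necessary condition in \eqref{JM}. For Brownian motion on $[0,1]$ and Taylor's function $\psi$, condition (c) with $F(t)=t$ follows from Khinchin's law of the iterated logarithm and (G2). This explains why the variation has an iterated logarithm, and not the single logarithm of L\'evy's modulus.
\end{rema}

\begin{rema}\label{rem:metric}\rm
No criterion for finite $2$-variation can be invariant under replacing $d$ by a comparable metric, as the conditions in \eqref{JM} are. Indeed, by Assouad's theorem \cite{Assouad} there is a curve $f:[0,1]\to\R^m$ with $|f(t)-f(s)|\sim|t-s|^{1/2}$. If $G$ is a standard normal vector in $\R^m$, then $X_t=\langle G,f(t)\rangle$ has finite $2$-variation, although its metric is comparable with that of Brownian motion.
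\end{rema}

\begin{rema}\rm
Any general criterion has to contain a criterion for boundedness of Gaussian processes, so a functional such as $\gamma_2$ cannot be avoided. Let $(\zeta_k)$ be any centered Gaussian sequence with bounded variances, let $p>1$ and
\[
X_t=\sum_{k\ge1}\zeta_k2^{-k/p}\cos(2\pi2^kt),\qquad t\in[0,1].
\]
If $\sup_k|\zeta_k|<\infty$, this Weierstrass series is $1/p$-H\"older. Conversely, a function of finite $p$-variation has Fourier coefficients $O(n^{-1/p})$. Hence $V_p(X)<\infty$ if and only if $\sup_k|\zeta_k|<\infty$.
\end{rema}

For the $p$-variation, Gaussianity can be replaced by comparison of moments. For paths in a metric space, $V_p$ is defined using distances in place of increments.

\begin{theo}\label{th:nongauss}
Let $p>0$ and let $(X_t)_{t\in T}$ take values in a separable metric space with metric $\varrho$. Assume that there is a constant $C$ such that every variable $N=\max_{s\in S}w_s\varrho(X_s,X_t)$, with $t\in T$, $S\subset T$ finite and $w_s\ge0$, satisfies $\|N\|_p\le C\|N\|_{p/2}<\infty$. Then
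\[
\E V_p(X)\ \sim_{p,C}\ \inf_{|F|\le1}\ \sup_{t\in T}\ \E\sup_{s\in T}\frac{\varrho(X_s,X_t)^p}{F[s,t]}.
\]
\end{theo}

By Kahane's inequality the assumption holds for Rademacher series, and for them the right-hand side has a geometric description by \cite{BLat}. By hypercontractivity it holds for processes in a finite sum of Wiener chaoses. It also holds for Gaussian rough paths with the homogeneous distance \cite{FV}, because their $j$-th level lies in the chaoses of order at most $j$.

\subsection{Proofs of Theorems \ref{th:iff}--\ref{th:nongauss}}

All four theorems rest on the following proposition, in which nothing is assumed about distributions. Let $\xi_{a,b}$, for $a<b$ in $T$, be non-negative random variables, and put
\[
V:=\sup_{t_0<\dots<t_n}\sum_{i=1}^n\xi_{t_{i-1},t_i},\qquad M_F(t):=\sup_{a\le t\le b,\ a<b}\frac{\xi_{a,b}}{F[a,b]}.
\]

\begin{prop}\label{prop}
{\rm(i)} If $F$ is a clock and $\sup_t\E M_F(t)\le B<\infty$, then $\E V\le B|F|$.

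{\rm(ii)} For every $\theta\in(0,1)$ there is a clock $F:T\to[0,1]$ such that
\begin{equation}\label{theta}
\sup_{t\in T}\E M_F(t)^\theta\le\frac4{1-\theta}\,\E V^\theta .
\end{equation}
\end{prop}

\noindent{\bf Proof.} First let $T=\{t_0<\dots<t_n\}$. For a discrete interval $I=\{k+1,\dots,l\}\subset\{1,\dots,n\}$ write $\xi_I=\xi_{t_k,t_l}$. The sum of $\xi_I$ over any family of disjoint discrete intervals is at most $V$. A clock corresponds to the weights $\nu_i=F[t_{i-1},t_i]$, and we write $\nu(I)=\sum_{i\in I}\nu_i$.

(i) If $\nu(I)=0$, then $\xi_I=0$ a.s., because $B<\infty$. Otherwise
\[
\xi_I=\sum_{i\in I}\nu_i\frac{\xi_I}{\nu(I)}\le\sum_{i\in I}\nu_iM_F(t_i).
\]
Thus $V\le\sum_{i=1}^n\nu_iM_F(t_i)$ a.s., and $\E V\le B|F|$. The case of infinite $T$ follows by monotone convergence.

(ii) We may assume that $B:=2\E V^\theta/(1-\theta)$ is finite. Let $\Sigma$ be the simplex of probability vectors $\nu=(\nu_1,\dots,\nu_n)$, and define
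\[
m_i(\nu):=\max_{I\ni i}\frac{\xi_I}{\nu(I)},\qquad \Sigma_i:=\{\nu\in\Sigma:\ \E m_i(\nu)^\theta\le B\}.
\]
With our conventions $\nu\mapsto m_i(\nu)$ is lower semicontinuous. By Fatou's lemma each $\Sigma_i$ is closed. By Lemma A, for every $\nu\in\Sigma$,
\[
\sum_{i:\ \nu_i>0}\nu_i\,\E m_i(\nu)^\theta\le\frac{\E(2V)^\theta}{1-\theta}\le B .
\]
Hence every $\nu\in\Sigma$ belongs to some $\Sigma_i$ with $\nu_i>0$. The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} states that closed subsets $\Sigma_1,\dots,\Sigma_n$ of the simplex with this property have a common point $\nu$. Put $F(t_k)=\nu_1+\dots+\nu_k$. Then $M_F(t_k)=\max(m_k(\nu),m_{k+1}(\nu))$, where $m_0=m_{n+1}=0$. So $\E M_F(t_k)^\theta\le2B$, which is \eqref{theta}.

Now let $T$ be arbitrary, and let $B$ be computed on the whole of $T$. The set $\mathcal F$ of non-decreasing functions $T\to[0,1]$ is compact in the product topology. For a finite $S\subset T$, let $M_{F,S}$ be the maximal function with $a,b$ restricted to $S$, and let
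\[
\mathcal F_S:=\{F\in\mathcal F:\ \E M_{F,S}(t)^\theta\le2B\ \text{for all }t\in S\}.
\]
The condition involves finitely many coordinates, so $\mathcal F_S$ is closed by Fatou's lemma. It is non-empty by the finite case, since a non-decreasing function $S\to[0,1]$ extends to $T$. Also $\mathcal F_{S\cup S'}\subset\mathcal F_S\cap\mathcal F_{S'}$. By compactness some $F$ belongs to all the sets $\mathcal F_S$, and monotone convergence gives \eqref{theta}.
\eop

We shall use (G2) in the following form. For fixed $F$, $t$ and $u>0$, the condition $M_F(x,t)\le u$ says that $|x_b-x_a|\le\psi^{-1}(uF[a,b])$ for all $a\le t\le b$. On any finite set of times it defines a closed, convex and symmetric set of vectors $x$, and so does the condition $N_F(x,t)\le u$. Passing to the limit along finite sets, we get for $\lambda\ge1$
\begin{align}
\P(M_F(X,t)>u)&\le\P(M_F(\lambda X,t)>u)^\lambda,\label{dilM}\\
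\P(N_F(X,t)>\lambda u)&\le\P(N_F(X,t)>u)^\lambda.\label{dilN}
\end{align}

\noindent{\bf Proof of Theorem \ref{th:iff}.} Clearly (b) implies (a). Since $0\in A_F(X,t)$, conditions (c) and (d) are equivalent by (G1).

(a)$\Rightarrow$(c). Choose $R>0$ such that the event $\Omega_0=\{V_\psi(X)\le R\}$ has probability $\eta>0$. Apply Proposition \ref{prop}(ii) with $\theta=1/2$ to $\xi_{a,b}=\psi(|X_b-X_a|)\mathbf 1_{\Omega_0}$. We obtain a clock $F$ such that for all $t$ and $u>0$,
\[
\P\big(\Omega_0\cap\{M_F(X,t)>u\}\big)\le8\sqrt{R/u}.
\]
For $u=256R/\eta^2$ this gives $\P(M_F(X,t)\le u)\ge\eta/2$, and hence $\P(N_{uF}(X,t)\le1)\ge\eta/2$. By \eqref{dilN}, $\P(N_{uF}(X,t)>\lambda)\le(1-\eta/2)^\lambda$ for all $\lambda\ge1$ and all $t$. Thus (c) holds for the clock $uF$.

(c)$\Rightarrow$(b). Write $N=N_F(X,t)$. For $a\le t\le b$ we have $|X_b-X_a|\le2N\psi^{-1}(F[a,b])$. Iterating $\Delta_2$, we get
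\[
M_F(X,t)\le D\,(2+2N)^{\log_2D}.
\]
By Markov's inequality and \eqref{dilN}, every moment of $N$ is bounded uniformly in $t$. So $\sup_t\E M_F(X,t)<\infty$, and Proposition \ref{prop}(i) gives (b).
\eop

\noindent{\bf Proof of Theorem \ref{th:clock}.} The first inequality is Proposition \ref{prop}(i). For the second one we may assume that $0<\E V_\psi(\lambda X)<\infty$, since a constant clock works if this expectation is zero. Put
\[
\theta:=\frac{1+1/\lambda}2,\qquad m:=\Big(\frac4{1-\theta}\Big)^{1/\theta}\E V_\psi(\lambda X).
\]
Then $\theta<1<\lambda\theta$. By Proposition \ref{prop}(ii) and Jensen's inequality, there is a clock with $|F|\le1$ and $\E M_F(\lambda X,t)^\theta\le m^\theta$ for all $t$. By \eqref{dilM} and Markov's inequality,
\[
\P(M_F(X,t)>mu)\le\P(M_F(\lambda X,t)>mu)^\lambda\le u^{-\lambda\theta},\qquad u\ge1 .
\]
Hence $\E M_F(X,t)\le m':=m\lambda\theta/(\lambda\theta-1)$, and the clock $m'F$ is as required.
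\eop

\noindent{\bf Proof of Theorem \ref{th:cov}.} \emph{Lower bound.} Suppose that $\E V_\psi(2X)<\infty$. The previous proof gives a clock with $|F|\le L\E V_\psi(2X)$ and $\E M_F(X,t)\le1$ for all $t$. In particular $\E\psi(|X_s-X_t|)\le F[s,t]$. Moreover,
\[
\P(N_{2F}(X,t)>1)\le\P(M_F(X,t)>2)\le1/2 .
\]
By \eqref{dilN} we have $\E N_{2F}(X,t)\le2$, and by (G1), $\gamma_2(A_{2F}(X,t))\le L$. Thus $2F$ satisfies \eqref{adm} for the process $X/L$, so that $\Gamma_\psi(X/L)\le L\E V_\psi(2X)$. It remains to replace $X$ by $X/2$.

\emph{Upper bound.} By (G1), after dividing $X$ by a universal constant, it suffices to show the following: if $\E\psi(|X_s-X_t|)\le F[s,t]$ and $\E N_F(X,t)\le1$ for all $s,t$, then $\E V_\psi(X/6)\le L|F|$.

Fix $t$ and $u>1$, and put $\zeta_s=(X_s-X_t)/\psi^{-1}(uF[s,t])$. Then $\E\sup_s|\zeta_s|\le1$. By Markov's inequality,
\[
\P(|\zeta_s|>1)=\P\big(\psi(|X_s-X_t|)>uF[s,t]\big)\le1/u .
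\]
Hence $\|\zeta_s\|_2\le1/r$, where $r>0$ is defined by $\P(|g|>r)=1/u$. By \eqref{gtail} we have $e^{-r^2}\le L/u$, so (G3) yields
\[
\P\Big(\sup_s|\zeta_s|>3\Big)\le e^{-2r^2}\le Lu^{-2}.
\]
If $\sup_s|\zeta_s|\le3$, then $|X_b-X_a|\le6\psi^{-1}(uF[a,b])$ for $a\le t\le b$, that is, $M_F(X/6,t)\le u$. Integrating over $u$ gives $\E M_F(X/6,t)\le L$, and Proposition \ref{prop}(i) completes the proof.
\eop

\noindent{\bf Proof of Theorem \ref{th:nongauss}.} Let $\xi_{a,b}=\varrho(X_a,X_b)^p$ and $N(t)=\sup_s\varrho(X_s,X_t)/F[s,t]^{1/p}$. Then $N(t)^p\le M_F(t)\le2^pN(t)^p$. The upper bound for $\E V_p(X)$ follows from Proposition \ref{prop}(i).

Conversely, let $\E V_p(X)<\infty$. Part (ii) with $\theta=1/2$ gives a clock with $|F|\le1$ and $\E N(t)^{p/2}\le8(\E V_p(X))^{1/2}$. In particular $X_s=X_t$ a.s.\ whenever $F[s,t]=0$. Applying the assumption to finite sets of the remaining points $s$, we get $\E N(t)^p\le64C^p\,\E V_p(X)$.
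\eop

\section{Moments and tails of the truncated variation and of the numbers of level crossings}\label{sec:tv}

\subsection{Main results}

For a pseudo-metric $d$ on $T$, a number $c>0$ and $a<b$ in $T$ put
\[
w_c(a,b):=\big(\gamma_2(T\cap[a,b],d)-c\big)_++d(a,b)\exp\Big(-\frac{c^2}{d(a,b)^2}\Big),
\]
and define
\[
Q_c=Q_c(T,d):=\sup_{t_0<\dots<t_n}\sum_{i=1}^nw_c(t_{i-1},t_i).
\]
The first term of $w_c$ accounts for intervals on which an oscillation of size $c$ is typical, and the second for those on which it is rare. We call a process $Y$ \emph{subgaussian with respect to $d$} if
\[
\P\big(|Y_t-Y_s|>x\,d(s,t)\big)\le2e^{-x^2/2}\qquad\text{for all }s,t\in T,\ x>0 .
\]

\begin{theo}\label{th:tvmean}
For every centered Gaussian process $X$ on $T\subset\R$ and every $c>0$,
\[
L^{-1}Q_{Lc}\le\E\TV^c(X)\le L\,Q_{c/L}.
\]
The upper bound holds for every process which is subgaussian with respect to $d$.
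\end{theo}

Combining the two bounds we get a comparison principle. By Remark \ref{rem:metric} it has no counterpart for the $2$-variation.

\begin{coro}
If $Y$ is subgaussian with respect to the metric of a centered Gaussian process $X$, then $\E\TV^{Lc}(Y)\le L\,\E\TV^c(X)$ for all $c>0$.
\end{coro}

Higher moments also involve the weak variances of sums of increments, as in \cite{BL25}. Let
\[
v_n:=\sup\Big\|\sum_{i=1}^m\varepsilon_i(X_{t_i}-X_{s_i})\Big\|_2,
\]
where the supremum is over $m\le n$, signs $\varepsilon_i$, and points $s_1<t_1\le s_2<\dots\le s_m<t_m$ of $T$. Put
\[
h_c(r):=\sup_{n\ge1}(rv_n-nc)_+,\qquad W_{c,q}:=\sup_{n\ge1}\sqrt q\,v_n\exp\Big(-\frac{n^2c^2}{q\,v_n^2}\Big).
\]

\begin{theo}\label{th:tvmom}
For every centered Gaussian process $X$ on $T\subset\R$, every $c>0$ and $q\ge1$,
\begin{equation}\label{mom}
L^{-1}\big(Q_{Lc}+W_{Lc,q}\big)\le\|\TV^c(X)\|_q\le L\big(Q_{c/L}+W_{c/L,q}\big).
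\end{equation}
Moreover, for $r>0$,
\begin{equation}\label{tails}
\P\big(\TV^{2c}(X)>LQ_{c/L}+h_c(r)\big)\le\P(g>r)\le\P\big(\TV^c(X)\ge h_c(r)\big).
\end{equation}
\end{theo}

For a continuous function $f$ on a compact interval, let $K(c,f)$ be the number of $c$-level crossings, that is, of passages of $f$ from a point of $c\Z$ to a neighbouring point of $c\Z$. By \cite[Sect.~3.2]{BL25}, $\TV^{2c}(f)\le cK(c,f)\le2\TV^{c/2}(f)$. Thus \eqref{mom} gives the following substitute for Rice's formula, which needs no smoothness.

\begin{coro}
If $X$ is a continuous centered Gaussian process on a compact interval, then for all $\rho\in\R$, $c>0$ and $q\ge1$,
\[
L^{-1}\big(Q_{Lc}+W_{Lc,q}\big)\le c\,\|K(c,X-\rho)\|_q\le L\big(Q_{c/L}+W_{c/L,q}\big).
\]
\end{coro}

\begin{rema}\rm
For fBm with Hurst index $H$ on $[0,1]$ we have $\gamma_2([a,b],d)\sim_H(b-a)^H$, whence $Q_c\sim_Hc^{1-1/H}$ for $c\le1$. By the Appendix of \cite{BL25}, $v_n\sim n^{1/2-H}$ if $H<1/2$ and $v_n\sim1$ otherwise. For large $u$, the solution of $h_c(r)=u$ therefore satisfies $r^2\sim_Hc^{1-2H}u^{1+2H}$ and $r^2\sim u^2$, respectively. These are the large deviation exponents of \cite{BL25}. Unlike the results of that paper, \eqref{tails} does not address deviations much smaller than the mean.
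\end{rema}

\subsection{Proofs of Theorems \ref{th:tvmean} and \ref{th:tvmom}}

\noindent{\bf Proof of Theorem \ref{th:tvmean}.} \emph{Lower bound.} Let $t_0<\dots<t_n$ and let $O_i$ be the oscillation of $X$ on $T\cap[t_{i-1},t_i]$. Then $\TV^c(X)\ge\sum_i(O_i-c)_+$. By Jensen's inequality and (G1),
\[
\E(O_i-c)_+\ge L^{-1}\big(\gamma_2(T\cap[t_{i-1},t_i],d)-Lc\big)_+ .
\]
With $d_i=d(t_{i-1},t_i)$ we also have, by \eqref{gtail},
\[
\E(O_i-c)_+\ge d_i\,\P(|g|>1+c/d_i)\ge L^{-1}d_i\exp(-2c^2/d_i^2).
\]
Hence $\E(O_i-c)_+\ge L^{-1}w_{Lc}(t_{i-1},t_i)$, and we sum over $i$.

\emph{Upper bound.} Let $Y$ be subgaussian with respect to $d$. We may assume that $T$ is finite. It suffices to show that $\E\TV^{c'}(Y)\le LQ_c$, where $c'$ is a universal multiple of $c$. Define the clock $F(t)=Q_c(T\cap(-\infty,t],d)$. Then $|F|=Q_c$ and $F[a,b]\ge w_c(a,b)$. We claim that
\begin{equation}\label{block}
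\E\TV^{c'}(Y,T\cap[a,b])\le L\,F[a,b]
\end{equation}
whenever $F[a,b]\le c$, and also whenever $a,b$ are neighbours in $T$.

Suppose first that $F[a,b]\le c$, and put $J=T\cap[a,b]$. Then $\gamma_2(J,d)\le2c$. Fix $t\in J$ and $u\ge2$, and let
\[
S_k=\{s\in J:\ uF[s,t]\le2^kc\},\qquad0\le k\le\lceil\log_2u\rceil .
\]
The last of these sets is $J$. For $s\in S_k$, the number $x=d(s,t)/(2^kc)$ satisfies
\[
e^{-2/x^2}\le xe^{-1/x^2}\le\frac{d(s,t)\exp(-c^2/d(s,t)^2)}{2^kc}\le\frac{F[s,t]}{2^kc}\le\frac1u .
\]
Thus $\diam S_k\le2^{k+1}c\sqrt{2/\log u}$. By (G4) with $r=\sqrt{3\log u}$, there is a universal $L_1\ge1$ such that
\[
\P\Big(\max_{s\in S_k}|Y_s-Y_t|>L_12^kc\Big)\le Lu^{-3}.
\]
If $k$ is the least index with $s\in S_k$, then $2^kc\le c+2uF[s,t]$. So, outside an event of probability at most $Lu^{-2}$, we have $|Y_s-Y_t|\le L_1(c+2uF[s,t])$ for all $s\in J$. With $c':=2L_1c$ this implies
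\[
\big(|Y_{s'}-Y_s|-c'\big)_+\le2L_1u\,F[s,s']\qquad\text{for all }s\le t\le s'\text{ in }J .
\]
Hence the maximal function of the variables $(|Y_{s'}-Y_s|-c')_+$ on $J$ has expectation at most $L$ at every $t\in J$. Proposition \ref{prop}(i) gives \eqref{block}.

If $a,b$ are neighbours, then, since $c'\ge2c$,
\[
\E\big(|Y_b-Y_a|-c'\big)_+\le\int_{c'}^\infty2\exp\Big(-\frac{y^2}{2d(a,b)^2}\Big)\,\mathrm dy\le3w_c(a,b),
\]
which is again \eqref{block}.

Now we cut $T$ into pieces, starting from $a=\min T$. If $F[a,\max T]\le c$, we take $[a,\max T]$ as the last piece. Otherwise let $b>a$ be the first point of $T$ with $F[a,b]>c$, and let $b^-$ be its predecessor. We take the pieces $[a,b^-]$ and $[b^-,b]$, and restart from $b$. There are at most $Q_c/c$ restarts, hence at most $2Q_c/c$ cuts, and every piece satisfies \eqref{block}. Since
\[
(x+y-c')_+\le(x-c')_++(y-c')_++c',
\]
each cut decreases the truncated variation by at most $c'$. Therefore $\E\TV^{c'}(Y)\le L|F|+2c'Q_c/c\le LQ_c$.
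\eop

\noindent{\bf Proof of Theorem \ref{th:tvmom}.} \emph{Lower bounds.} If $Z$ is one of the sums in the definition of $v_n$, then $\TV^c(X)\ge|Z|-nc$. For $0<u<h_c(r)$ we can choose $n$ and $Z$ with $r\|Z\|_2-nc>u$, so that $\P(\TV^c(X)>u)\ge\P(g>r)$. Letting $u\uparrow h_c(r)$ proves the second inequality in \eqref{tails}, which is trivial if $h_c(r)=0$. With $v=\|Z\|_2$, by \eqref{gtail},
\[
\|\TV^c(X)\|_q\ge\sqrt q\,v\ \P\big(|g|>nc/v+\sqrt q\big)^{1/q}\ge L^{-1}\sqrt q\,v\exp\Big(-\frac{2n^2c^2}{qv^2}\Big).
\]
Hence $\|\TV^c(X)\|_q\ge L^{-1}W_{2c,q}$. Together with Theorem \ref{th:tvmean} this proves the lower bound in \eqref{mom}.

\emph{Upper bounds.} We use isoperimetry in the manner of Cass, Litterer and Lyons \cite{CLL}. We may assume that $T$ is finite and that $X=UG$, where $U$ is a matrix and $G$ is a standard normal vector. The set $\{z:\TV^c(Uz)\le2\E\TV^c(X)\}$ has Gaussian measure at least $1/2$. If $|y|\le r$ and $c'>0$, then $\TV^{c'}(Uy)\le h_{c'}(r)$ by the Cauchy--Schwarz inequality. Also $\TV^{c+c'}(f+f')\le\TV^c(f)+\TV^{c'}(f')$. So (G3) gives
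\begin{equation}\label{iso}
\P\big(\TV^{c+c'}(X)>2\E\TV^c(X)+h_{c'}(r)\big)\le\P(g>r),\qquad r\ge0 .
\end{equation}
Taking $c'=c$ and using Theorem \ref{th:tvmean}, we get the first inequality in \eqref{tails}.

If $rv_n>2nc$, write $r/2=nc/v_n+x\sqrt q$ with $x>0$. Then
\[
(rv_n-2nc)\,e^{-r^2/(4q)}\le2xe^{-x^2}\sqrt q\,v_n\exp\Big(-\frac{n^2c^2}{qv_n^2}\Big)\le W_{c,q}.
\]
Thus $h_{2c}(r)\le W_{c,q}e^{r^2/(4q)}$. By \eqref{iso} with $c'=2c$, the variable $(\TV^{3c}(X)-2\E\TV^c(X))_+$ is stochastically dominated by $W_{c,q}e^{g^2/(4q)}$. Since $\E e^{g^2/4}=\sqrt2$, we obtain
\[
\|\TV^{3c}(X)\|_q\le2\E\TV^c(X)+\sqrt2\,W_{c,q},
\]
and Theorem \ref{th:tvmean} gives the upper bound in \eqref{mom}.
\eop

\section{A series test}\label{sec:test}

The process in Remark \ref{rem:metric} has finite rank, so its increments at different scales can be almost collinear. If this is excluded, the criterion depends only on the size of the increments. We say that $X$ has \emph{non-collinear increments} if there is $\rho<1$ such that
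\begin{equation}\label{nd}
\big|\E(X_t-X_s)(X_u-X_t)\big|\le\rho\,d(s,t)\,d(t,u)\qquad\text{for all }s<t<u\text{ in }T.
\end{equation}
This holds for all processes with independent increments. It also holds for fBm restricted to an arbitrary set. Indeed, the correlation of two adjacent increments of fBm is a continuous function of the ratio of their lengths, has modulus less than $1$, and tends to $0$ as the ratio tends to $0$ or $\infty$.

For a clock $F$ and $k\in\Z$ put $\sigma_k(t):=\sup\{d(s,t):\ s\in T,\ F[s,t]\le2^{-k}\}$.

\begin{theo}\label{th:test}
Let $X$ be a centered Gaussian process on $T\subset\R$ and let $\psi$ satisfy $\Delta_2$. If for some clock $F$ and some $\lambda>0$
\begin{equation}\label{test}
\sup_{t\in T}\ \sum_{k\in\Z}\exp\Big(-\lambda\,\frac{\psi^{-1}(2^{-k})^2}{\sigma_k(t)^2}\Big)\le\frac12,
\end{equation}
then $V_\psi(X)<\infty$ a.s. If $X$ has non-collinear increments, this condition is also necessary.
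\end{theo}

\noindent{\bf Proof.} Write $\varphi_k=\psi^{-1}(2^{-k})$ and $b_k(t)=\sigma_k(t)/\varphi_k$. By $\Delta_2$ we have $\psi^{-1}(Dy)\ge2\psi^{-1}(y)$. So for an integer $m\ge1$ with $2^m\ge D$,
\begin{equation}\label{geom}
\varphi_{k+m}\le\varphi_k/2,\qquad k\in\Z .
\end{equation}

\emph{Sufficiency.} By \eqref{test}, $b_k(t)\le B:=\sqrt{\lambda/\log2}$ for all $k$ and $t$. In particular $d(s,t)=0$ whenever $F[s,t]=0$. Fix $t$ and put
\[
S_k=\{s:F[s,t]\le2^{-k}\},\qquad Z_k=\sup_{s\in S_k}|X_s-X_t|/\varphi_k .
\]
We have $\diam S_k\le2B\varphi_k$. For $j\ge k$, the set $S_k$ is covered by $2^{j-k+1}$ sets on which $F$ varies by at most $2^{-j}$, and each of them has diameter at most $B\varphi_j$. By Dudley's bound and \eqref{geom},
\[
\E Z_k\le LB\sum_{j\ge k}\sqrt{j-k+2}\ \frac{\varphi_j}{\varphi_k}\le C_\psi B .
\]
For $x\ge1$, by (G3) and \eqref{test},
\[
\P\Big(\sup_kZ_k>C_\psi B+x\sqrt{2\lambda}\Big)\le\sum_ke^{-\lambda x^2/b_k(t)^2}\le2^{-x^2}.
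\]
Since $N_{2F}(X,t)\le\sup_kZ_k$, condition (c) of Theorem \ref{th:iff} holds.

\emph{Necessity.} By Theorem \ref{th:iff} there are a clock $F$ and $B>0$ with $\E N_F(X,t)\le B$ for all $t$. Then $b_k(t)\le2B$. Fix $t$, and for $j\ge0$ let $\mathcal K_j=\{k:b_k(t)>2^{-j}B\}$. For each $k\in\mathcal K_j$ choose $s_k$ with
\[
F[s_k,t]\le2^{-k},\qquad d(s_k,t)>2^{-j}B\varphi_k .
\]
The variables $\zeta_k=(X_{s_k}-X_t)/\varphi_k$ satisfy $\E\sup_k|\zeta_k|\le B$. Split $\mathcal K_j$ into $2m(j+2)$ classes, according to the sign of $s_k-t$ and the residue of $k$ modulo $m(j+2)$. If $k<l$ are in the same class, then by \eqref{geom}
\[
0<d(s_l,t)\le2B\varphi_l\le2^{-j-1}B\varphi_k<d(s_k,t)/2 .
\]

Consider the triangle in $L^2$ with vertices $X_t,X_{s_k},X_{s_l}$. One of the times $s_k,s_l$ lies between $t$ and the other one. By \eqref{nd}, the sine of the angle at the corresponding vertex is at least $\kappa:=\sqrt{1-\rho^2}$. So twice the area of the triangle is at least
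\[
\kappa\,d(s_l,t)\,d(s_k,s_l)\ge\kappa\,d(s_l,t)\,d(s_k,t)/2 .
\]
Hence the distance from $X_{s_k}-X_t$ to the line spanned by $X_{s_l}-X_t$ is at least $\kappa\,d(s_k,t)/2$. It follows that $\|\zeta_k-\zeta_l\|_2\ge\kappa2^{-j-1}B$. By Sudakov's minoration, each class has at most $\exp(L4^j/\kappa^2)$ elements.

If $b_k(t)>0$ and $j$ is the least index with $k\in\mathcal K_j$, then $b_k(t)\le2^{1-j}B$. Therefore
\[
\sum_{k\in\Z}e^{-\lambda/b_k(t)^2}\le\sum_{j\ge0}2m(j+2)\exp\Big(4^j\Big(\frac L{\kappa^2}-\frac\lambda{4B^2}\Big)\Big).
\]
The right-hand side does not depend on $t$ and is at most $1/2$ for large $\lambda$.
\eop

\begin{rema}\rm
The sufficient condition in \eqref{JM} corresponds to one particular clock. If $F(t)$ is the $\Psi$-variation of $d$ up to time $t$, then $\sigma_k(t)\le C2^{-k/p}(\log k)^{-1/2}$ for $k\ge2$, and \eqref{test} holds for large $\lambda$.
\end{rema}

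\begin{rema}\rm
The freedom to choose the clock matters even for Brownian motion $W$ on a Cantor set. Let $\ell_0=1$, $T_0=[0,1]$ and $\ell_j=2^{-2^{2^j}}$ for $j\ge1$. To obtain $T_j$, cut each interval of $T_{j-1}$ into closed pieces of length $\ell_j$ and keep the odd-numbered ones. Let $T=\bigcap_jT_j$. The gaps of $T$ created at step $j$ have lengths $\sim\ell_j$ and total length $\sim2^{-j}$, while $\log\log(1/\ell_j)\sim2^j$. So the sufficient condition in \eqref{JM} fails for $p=2$.

Nevertheless $V_2(W,T)<\infty$ a.s. Let $\mu$ be the probability measure on $T$ which gives mass $2^j\ell_j$ to each interval of $T_j$. Let $F$ be the distribution function of the finite measure $\mu+\sum_{j\ge1}j\,\mathrm{Leb}|_{T_{j-1}}$. Points $s,t\in T$ with $\ell_j\le|s-t|<\ell_{j-1}$ lie in the same interval of $T_{j-1}$. Hence $F[s,t]\ge j|s-t|$, and $F[s,t]\ge2^{j-2}|s-t|$ if $|s-t|\ge8\ell_j$. Summing the Brownian maximal inequality over the dyadic scales of $|s-t|$, we get for every $t\in T$
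\[
\P(N_F(W,t)>x)\le4\sum_{j\ge1}\Big(3e^{-jx^2/4}+2^{2^j}e^{-2^{j}x^2/16}\Big).
\]
Thus condition (c) of Theorem \ref{th:iff} holds.
\end{rema}

\section{Limiting $\psi$-variation and tightness}\label{sec:lim}

In this section $T=[0,1]$ and $X$ is a centered Gaussian process with continuous paths. For a continuous function $f$, let $V^\delta_\psi(f)$ be the $\psi$-variation restricted to partitions of $[0,1]$ of mesh less than $\delta$. The \emph{limiting $\psi$-variation} is $V_\psi^*(f):=\lim_{\delta\to0}V_\psi^\delta(f)$. For a finite Borel measure $\mu$ on $[0,1]$ with full support put
\[
M_\mu^\delta(f,t):=\sup\left\{\frac{\psi(|f(b)-f(a)|)}{\mu([a,b])}:\ 0\le a\le t\le b\le1,\ 0<b-a<\delta\right\},
\]
and let $M_\mu:=M_\mu^\infty$ and $\Lambda_\mu:=\lim_{\delta\to0}M^\delta_\mu$. A slight enlargement of $[a,b]$ changes the quotient arbitrarily little. So $a$ and $b$ may be taken rational, and these functions are jointly measurable in $(f,t)$.

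For $b-a<\delta$ we have $\psi(|f(b)-f(a)|)\le\int_{[a,b]}M_\mu^\delta(f,t)\,\mu(\mathrm dt)$. The intervals of a partition overlap only at their endpoints. Denoting by $\mathrm{At}$ the set of atoms of $\mu$, we thus have, for $0<\delta\le\infty$,
\begin{equation}\label{int}
V_\psi^\delta(f)\le\int_{[0,1]}M_\mu^\delta(f,t)\,\mu(\mathrm dt)+\int_{\mathrm{At}}M_\mu^\delta(f,t)\,\mu(\mathrm dt).
\end{equation}
For a clock $F$, extended by constants outside $[0,1]$, let $\mu_F$ be the sum of its Stieltjes measure and the Lebesgue measure on $[0,1]$. Then $\mu_F([a,b])\ge F[a,b]$, so for each $t$
\begin{equation}\label{muF}
M_{\mu_F}(X,t)\le M_F(X,t)\quad\text{a.s.}
\end{equation}

\subsection{Taylor's formula for general Gaussian processes}

For Brownian motion, Taylor \cite{Taylor} identified the limiting variation with the constant in a local law of the iterated logarithm. With a suitable measure this is true in general.

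\begin{theo}\label{th:taylor}
Let $\psi$ satisfy $\Delta_2$ and let $V_\psi(X)<\infty$ a.s. Then there is a deterministic finite measure $\mu$ with full support such that $\int\E M_\mu(X,t)\,\mu(\mathrm dt)<\infty$. For every such $\mu$,
\[
V_\psi^*(X)=\int_{[0,1]}\Lambda_\mu(X,t)\,\mu(\mathrm dt)\quad\text{a.s.}
\]
\end{theo}

\noindent{\bf Proof.} By Theorem \ref{th:iff} and $\Delta_2$, $\E V_\psi(2X)<\infty$. So $\mu$ exists by Theorem \ref{th:clock} and \eqref{muF}. For any such $\mu$, almost every path $f$ satisfies $\int M_\mu(f,t)\,\mu(\mathrm dt)<\infty$. Fix such a path. By continuity of $f$, $\Lambda_\mu(f,\cdot)$ vanishes on $\mathrm{At}$. Dominated convergence in \eqref{int} gives $V_\psi^*(f)\le\int\Lambda_\mu(f,t)\,\mu(\mathrm dt)$.

For the opposite inequality fix $\delta>0$. Let $\nu$ be the Stieltjes measure of the non-decreasing function $t\mapsto V^\delta_\psi(f,[0,t])$. Its total mass is $V_\psi^\delta(f)$, and $\psi(|f(b)-f(a)|)\le\nu([a,b])$ whenever $b-a<\delta$. By the differentiation theorem for measures on the line, for $\mu$-a.e.\ $t$ the ratio $\nu(I)/\mu(I)$ tends to the density of the absolutely continuous part of $\nu$ with respect to $\mu$, as the intervals $I\ni t$ shrink to $t$. Hence $\int\Lambda_\mu(f,t)\,\mu(\mathrm dt)\le V_\psi^\delta(f)$, and we let $\delta\to0$.
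\eop

\subsection{Tightness in the $p$-variation norm}

Let $p\ge1$, $\psi(x)=x^p$ and $X_0=0$. Let $B_p$ be the non-separable Banach space of functions on $[0,1]$ with $f(0)=0$ and finite norm $V_p(f)^{1/p}$. The law of $X$ is \emph{tight in $B_p$} if and only if almost all paths lie in one separable closed subspace of $B_p$. As shown in \cite{JM}, this does not follow from $V_p(X)<\infty$.

A set $A$ of centered jointly Gaussian variables with $\E\sup_{\zeta\in A}|\zeta|<\infty$ is called a \emph{GC-set} if
\[
\omega_A(\delta):=\E\sup\{|\zeta-\zeta'|:\ \zeta,\zeta'\in A,\ \|\zeta-\zeta'\|_2\le\delta\}\longrightarrow0\qquad\text{as }\delta\to0 .
\]
Such sets are characterized by majorizing measures in \cite{Tal87}. So the next criterion, like that of Theorem \ref{th:iff}, is a condition on the covariance.

\begin{theo}\label{th:tight}
The law of $X$ is tight in $B_p$ if and only if there is a clock $F$ such that $\sup_t\gamma_2(A_F(X,t))<\infty$ and every $A_F(X,t)$ is a GC-set.
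\end{theo}

\noindent{\bf Proof.} Let $(g_i)$ be an orthonormal basis of the Gaussian space spanned by $X$, and let $R_n\zeta=\zeta-\sum_{i\le n}g_i\E(g_i\zeta)$. Both conditions in the theorem imply $\E V_p(X)<\infty$, by Theorem \ref{th:iff}. Then the norm of $X$ in $B_p$ has all moments by (G2), and the continuous functions $f_i(t)=\E(g_iX_t)$ belong to $B_p$.

We first note that tightness is equivalent to
\begin{equation}\label{Rn}
\E V_p(R_nX)\longrightarrow0 .
\end{equation}
Indeed, \eqref{Rn} implies that $X$ lies a.s.\ in the closed span of the $f_i$. Conversely, if the law is tight, then $X$ is a $p$-integrable vector in a separable Banach space. The vector $X-R_nX$ is its conditional expectation given $g_1,\dots,g_n$, so \eqref{Rn} follows from the martingale convergence theorem.

\emph{Sufficiency.} We have $M_F(R_nX,t)\le2^pN_F(R_nX,t)^p$. By \eqref{dilN},
\[
\E M_F(R_nX,t)\le C_p\big(\E N_F(R_nX,t)\big)^p .
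\]
By Lemma B, the right-hand side is bounded uniformly in $n$ and $t$, and tends to $0$ for each $t$. Now \eqref{Rn} follows from \eqref{int} with $\delta=\infty$ and $\mu=\mu_F$, from \eqref{muF}, and from dominated convergence.

\emph{Necessity.} Put $n_0=0$ and choose $n_1<n_2<\dots$ with $\E V_p(R_{n_k}X)\le4^{-k}$. By Theorem \ref{th:clock} there are clocks $F_k$, $k\ge0$, with $F_k(0)=0$, $|F_k|\le C4^{-k}$ and $\sup_t\E M_{F_k}(R_{n_k}X,t)\le1$. Here $C$ does not depend on $k$. Then $F=\sum_k2^kF_k$ is a clock, and for all $t$ and $k\ge0$,
\[
\E N_F(R_{n_k}X,t)^p\le\E M_F(R_{n_k}X,t)\le2^{-k}.
\]
The case $k=0$ and (G1) give $\sup_t\gamma_2(A_F(X,t))<\infty$. Letting $k\to\infty$, we see from Lemma B that each $A_F(X,t)$ is a GC-set.
\eop

\section*{Appendix}

\subsection*{Gaussian inequalities}

We use the elementary bound
\begin{equation}\label{gtail}
\P(|g|>x)\ge L^{-1}e^{-x^2},\qquad x\ge0,
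\end{equation}
and the following known results. Below, $A$ is a set of centered jointly Gaussian variables.

\medskip\noindent
{\bf(G1) Majorizing measure theorem} \cite{Tal87,Tal21}. If $0\in A$, then $\E\sup_{\zeta\in A}|\zeta|\sim\gamma_2(A)$. In particular, if $\mathcal N(\varepsilon)$ is the largest cardinality of an $\varepsilon$-separated subset of $A$, we have Sudakov's minoration and Dudley's bound:
\[
L^{-1}\sup_{\varepsilon>0}\varepsilon\sqrt{\log\mathcal N(\varepsilon)}\le\E\sup_{\zeta\in A}|\zeta|\le L\int_0^\infty\sqrt{\log\mathcal N(\varepsilon)}\,\mathrm d\varepsilon .
\]

\noindent
{\bf(G2) Dilations.} If $Z$ is a centered Gaussian vector in $\R^n$, the set $C\subset\R^n$ is closed, convex and symmetric, and $\lambda\ge1$, then
\[
\P(Z\notin\lambda C)\le\P(Z\notin C)^\lambda .
\]
Indeed, the theorem of Lata{\l}a and Oleszkiewicz \cite{LO} states that $\P(Z\in C)=\P(|g|\le a)$ implies $\P(Z\in\lambda C)\ge\P(|g|\le\lambda a)$. The function $a\mapsto\log\P(|g|>a)$ is concave and vanishes at $0$, which gives the stated form.

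\medskip\noindent
{\bf(G3) Isoperimetry and concentration} (Borell, Sudakov and Tsirelson; see \cite{Ledoux}). Let $G$ be a standard normal vector and let $C$ be closed with $\P(G\in C)\ge1/2$. Then $\P(\operatorname{dist}(G,C)>r)\le\P(g>r)$ for $r\ge0$. If $Z=\sup_{\zeta\in A}|\zeta|$ is integrable and $\sigma=\sup_{\zeta\in A}\|\zeta\|_2$, then $\P(Z>\E Z+x)\le e^{-x^2/(2\sigma^2)}$ for $x>0$.

\medskip\noindent
{\bf(G4) Generic chaining} \cite{Tal21,Dirksen}. If $Y$ is subgaussian with respect to $d$ on a finite set $S$, then for $r>0$
\[
\P\Big(\max_{s,t\in S}|Y_s-Y_t|>L\big(\gamma_2(S,d)+r\diam S\big)\Big)\le Le^{-r^2}.
\]

\subsection*{Lemmas A and B}

The first lemma is the classical weak type inequality for the uncentered maximal function on the line, followed by Kolmogorov's inequality. What matters for us is that the constant does not depend on the measure.

\medskip\noindent
{\bf Lemma A.} \emph{Let numbers $\xi_I\ge0$ be indexed by the discrete intervals $I\subset\{1,\dots,n\}$, and suppose that their sum over any family of disjoint intervals is at most $V$. Let $\nu$ be a probability vector and $m_i=\max_{I\ni i}\xi_I/\nu(I)$. Then for $\theta\in(0,1)$,}
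\[
\sum_{i:\ \nu_i>0}\nu_im_i^\theta\le\frac{(2V)^\theta}{1-\theta}.
\]

\noindent{\bf Proof.} For $u>0$, the set $\{i:m_i>u\}$ is the union of the intervals $I$ with $\xi_I>u\nu(I)$. Take a minimal subfamily $I_1,I_2,\dots$ with the same union, ordered by left endpoints. By minimality the right endpoints increase too, and $I_j\cap I_{j+2}=\emptyset$. So the intervals with odd indices are disjoint, and so are those with even indices. Hence $\nu\{i:m_i>u\}\le2V/u$, and
\[
\sum_{i:\ \nu_i>0}\nu_im_i^\theta\le\int_0^\infty\theta u^{\theta-1}\min(1,2V/u)\,\mathrm du=\frac{(2V)^\theta}{1-\theta}.
\]
\eop

The second lemma is a standard description of GC-sets.

\medskip\noindent
{\bf Lemma B.} \emph{Let $A$ be a subset of a Gaussian space with orthonormal basis $(g_i)$. Put $R_n\zeta=\zeta-\sum_{i\le n}g_i\E(g_i\zeta)$ and $r_n=\E\sup_{\zeta\in A}|R_n\zeta|$, and assume that $r_0<\infty$. Then $(r_n)$ is non-increasing, and $r_n\to0$ if and only if $A$ is a GC-set.}

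\medskip\noindent
{\bf Proof.} The operator $R_n$ is the conditional expectation given $(g_i)_{i>n}$, so monotonicity follows from Jensen's inequality. By Sudakov's minoration, $A$ has a finite $\delta$-net $A_\delta$ for each $\delta>0$. By Jensen's inequality again,
\[
r_n\le\E\max_{\zeta\in A_\delta}|R_n\zeta|+\omega_A(\delta),
\]
and the first term tends to $0$ as $n\to\infty$. Conversely, the Cauchy--Schwarz inequality gives $\omega_A(\delta)\le\delta\sqrt n+2r_n$.
\eop

\end{document}
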